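\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Xo}{X^\circ}
\newcommand{\Xc}{\check X^\circ}
\newcommand{\bT}{\mathbf T}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fB}{\mathfrak B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\hn}{\widehat\nabla}
\newcommand{\inv}{^{-1}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

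\begin{document}

\title[Special Lagrangian fibrations and mirror symmetry]
{Special Lagrangian fibrations and mirror symmetry for Grassmannians and flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a Grassmannian $Gr_{n-k}(\C^n)$ with $k$ and $n$ coprime, or the full flag variety of a simple group whose Weyl group contains $-1$. We prove the Strominger-Yau-Zaslow conjecture, in its Ricci-flat form, for the complement $\Xo$ of the standard anticanonical divisor in $X$. First we construct a complete Ricci-flat K\"ahler metric on $\Xo$. Next we fibre the whole of $\Xo$ over $\R^{\dim X}$ by compact special Lagrangian subvarieties, which are tori away from a discriminant of codimension two. Lastly we show that the dual torus fibration is the corresponding fibration for the Langlands dual group, whose total space is the domain of the Landau-Ginzburg model of Rietsch and Marsh-Rietsch. In this picture the superpotential is a sum of Stokes multipliers, and for a Grassmannian all of its critical points lie on one fibre.
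\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The mirror of a homogeneous space $X=G/P$ is a regular function $W_q$ on an affine Calabi-Yau variety $\Xc$, which is an open subset of a homogeneous space for the Langlands dual group. It was defined by Rietsch \cite{Ri}. For Grassmannians, Marsh and Rietsch \cite{MR} wrote it in Pl\"ucker coordinates and recovered the Dubrovin connection of $X$ from it. The corresponding theorem is now known for minuscule $G/P$ by Lam and Templier \cite{LT}, and for all $G/P$ by Chow \cite{Ch}.

These theorems verify that $\Xc$ is a mirror without deriving it from the geometry of $X$. A derivation is predicted by the conjecture of Strominger, Yau and Zaslow \cite{SYZ}, as adapted to Fano manifolds by Auroux \cite{Au}. Namely, the complement $\Xo$ of an anticanonical divisor in $X$ should be fibred by special Lagrangian tori, and $\Xc$ should be fibred by the dual tori. In this paper we construct both fibrations, for complete Ricci-flat metrics and with their singular fibres, for two infinite families of homogeneous spaces.

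As an illustration, take $X=Gr_2(\C^5)$. Our fibration has base $\R^4\times\C$, and its fibre over $(\mu,b)$ with $b\ne0$ is the product of a real $4$-torus with the elliptic curve $y^2=x^3+b$. The mirror has a fibration of the same kind, and the ten critical points of $W_q$ lie on a single fibre with $b=0$. For a full flag variety the Langlands dual group comes from the following calculation. The first homology of a smooth fibre has a basis labelled by coroots $\beta_1^\vee,\dots,\beta_N^\vee$. It is dual to the analogous lattice labelled by the roots $\beta_i$, by means of the unitriangular matrix with entries $\beta_i(\beta_j^\vee)$ for $j<i$.

Earlier work on torus fibrations in this setting is symplectic. Nishinou, Nohara and Ueda \cite{NNU} used the Gelfand-Cetlin system, which sees one torus chart of the mirror. Hong, Kim and Lau \cite{HKL} recovered the mirror of a Grassmannian of $2$-planes using immersed Lagrangians, and Yu and Yuan \cite{YY} gave a non-archimedean dual fibration for $Gr_2(\C^4)$. In complex dimension two, special Lagrangian fibrations for complete Ricci-flat metrics were constructed by Collins, Jacob and Lin \cite{CJL}.

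Our method is to split off a torus from $\Xo$, to recognise the remaining factor as a space of Stokes data on the affine line, and to use its Hitchin system. Several of the ideas are due to others.
\begin{itemize}
\item That Hitchin systems give dual special Lagrangian fibrations is due to Hausel and Thaddeus \cite{HT}, and their Langlands duality on a compact curve to Donagi and Pantev \cite{DP}.
\item The relation between Grassmannians and Stokes data appears in \cite{GMN} for $k=2$ and in \cite{STWZ} in general. The varieties of Stokes data we need are among those of \cite{BY,BBMY}.
\item The hyperk\"ahler quotient of Section~\ref{s:metric} follows Biquard and Boalch \cite{BB}, who treat unramified singularities for $GL_k$. An extension to the ramified $SL_k$ spaces was anticipated by Fredrickson and Neitzke \cite{FN}, whose circle action we also use.
\end{itemize}
Since we need arbitrary simple groups, we carry out the construction of the metric and give a direct proof that it is complete.

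The result has two limitations. First, our hypotheses on $X$ say that a certain Weyl group element has no fixed vectors. This is used throughout, and we prove nothing for the other $G/P$. Second, we describe $W_q$ in terms of the fibration but do not identify it with a count of holomorphic discs bounded by our tori.

The paper is organised as follows. We introduce the two sides of the duality and state the main results in Sections~\ref{s:A} to~\ref{s:main}. Section~\ref{s:Stokes} is algebraic and describes $\Xo$ by Stokes data. The metric is constructed in Section~\ref{s:metric} and the fibration in Section~\ref{s:Hitchin}. The lattices are compared in Section~\ref{s:lattice}, and the last two sections finish the proofs.

\section{The $A$-model introduction}\label{s:A}

Throughout, $X$ is one of the following varieties, and $N=\dim_\C X$.

\smallskip
\noindent{\bf Case (Gr).} Here $X=Gr_{n-k}(\C^n)$ with $\gcd(k,n)=1$. By duality of Grassmannians we may assume $k\le n/2$. A point of $X$ is the kernel of a $k\times n$ matrix with columns $v_1,\dots,v_n$. Put $v_{i+n}=(-1)^{k-1}v_i$ and
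\[
p_i=\det(v_{i+1},\dots,v_{i+k}),\qquad \Xo=\{p_1\cdots p_n\neq0\}.
\]
The torus $\bT=(\C^*)^n/\C^*$ acts by rescaling the columns.

\smallskip
\noindent{\bf Case (Fl).} Here $X=G/B_+$, where $G$ is simple and simply connected and the longest element $w_0$ of its Weyl group is $-1$. Thus $G$ has type $A_1$, $B_r$, $C_r$, $D_{2r}$, $E_7$, $E_8$, $F_4$ or $G_2$. We fix opposite Borel subgroups $B_\pm=TU_\pm$ and put
\[
\Xo=(B_-B_+\cap B_+w_0B_+)/B_+,\qquad \bT=T.
\]

In both cases $X\setminus\Xo$ is an anticanonical divisor. Let $\Omega$ be the holomorphic volume form on $\Xo$ with simple poles along it. It is unique up to a scalar and is $\bT$-invariant; see \cite[Section~8]{MR} and \cite[Section~7]{Ri}.

Suppose that $\omega$ is a K\"ahler form for which $\Omega$ is parallel. A real $N$-dimensional subvariety $L$ is \emph{special Lagrangian} if $\omega$ and $\im\Omega$ vanish on its smooth locus, the phase of $\Omega$ having been fixed. Let $L$ be a smooth fibre of a special Lagrangian torus fibration, and let $v$ be a tangent vector to the base, viewed as a normal field along $L$. By \cite{Mc}, the $1$-form $\iota_v\omega$ is harmonic, and its Hodge dual is a fixed multiple of $\iota_v\im\Omega$. Define
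\[
\mathsf a(v)=[\iota_v\omega]\in H^1(L,\R),\qquad
\mathsf c(v)=\frac{[*\iota_v\omega]}{\operatorname{vol}L}\in H^{N-1}(L,\R)=H_1(L,\R).
\]
These isomorphisms are the symplectic and the complex affine structure of the base. The composite $\mathsf g=\mathsf a\,\mathsf c\inv$ is a positive definite inner product on $H_1(L,\R)$.

\begin{defn}[compare \cite{Hi2}]\label{d:dual}
Two special Lagrangian torus fibrations over the same base, with fibres $L$ and $\check L$, are \emph{dual} if there is a perfect pairing of local systems $H_1(L,\Z)\times H_1(\check L,\Z)\to\Z$ under which $\mathsf a=\check{\mathsf c}$ and $\mathsf c=\check{\mathsf a}$.
\end{defn}

In this situation $\check L$ is, up to translation, the torus of flat $U(1)$-connections on $L$, and the symplectic and complex affine structures are interchanged.

\section{The $B$-model introduction}\label{s:B}

The mirror variety $\Xc$ is given by the construction of Section~\ref{s:A} for the Langlands dual group. Objects attached to it carry a check when there is a risk of confusion.

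In case (Gr), a point of $\Xc\subset Gr_k((\C^n)^*)$ is the row span of a $k\times n$ matrix. The superpotential of \cite{MR} is
\begin{equation}\label{e:WGr}
W_q=\sum_{i=1}^n q^{\delta_{i,n-k}}\,\frac{\widehat p_i}{p_i},\qquad
\widehat p_i=\det(v_{i+1},\dots,v_{i+k-1},v_{i+k+1}).
\end{equation}

In case (Fl), we work in the simply connected group with the dual root system, and let $\dot w_0$ be the representative of $w_0$ which enters the definition in \cite{Ri}. Each point of $\Xc$ is $bB_+$ for a unique $b\in B_-$ of the form $u_1\dot w_0u_2$ with $u_1,u_2\in U_+$. The superpotential is
\begin{equation}\label{e:WFl}
W_q=\sum_{i=1}^r\bigl(q_i\,e_i^*(u_1)+e_i^*(u_2)\bigr),
\end{equation}
where $e_1^*,\dots,e_r^*$ are the simple root coordinates on $U_+$.

\section{Main results}\label{s:main}

\begin{thm}\label{t:main}
Let $X$ be as in case {\rm(Gr)} or case {\rm(Fl)}.
\begin{enumerate}
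\item[(a)] The variety $\Xo$ has a complete Ricci-flat K\"ahler metric for which $\Omega$ is parallel.
\item[(b)] There is a proper surjective $C^\infty$ map $\pi:\Xo\to\R^N$, all of whose fibres are connected and special Lagrangian for this metric. It is a torus bundle outside a real algebraic subset of $\R^N$ of codimension at least two.
\item[(c)] The mirror $\Xc$ has a metric and a fibration $\check\pi:\Xc\to\R^N$ with the same properties, and outside the same subset the fibrations $\pi$ and $\check\pi$ are dual.
\end{enumerate}
\end{thm}

The proof occupies Sections~\ref{s:Stokes} to~\ref{s:completion}. Auroux works with a metric on the compact variety, and in that setting we have the following consequence.

\begin{cor}\label{c:compact}
For any compact subset of $\R^N$ there is a K\"ahler form on $X$ which agrees with the Ricci-flat one near all the fibres of $\pi$ over that subset.
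\end{cor}

The construction presents $\Xo$ as $(\bT\times M)/\Gamma$, where $M$ is a variety of Stokes data and $\Gamma$ is finite, and similarly for $\Xc$. In case (Fl) a point of $M$ is a triple $(S_1,S_2,S_3)$ of Stokes factors. In case (Gr) it is a configuration of subdominant solutions $v_1,\dots,v_n$ of a differential equation.

\begin{thm}\label{t:W}
In case {\rm(Fl)}, the superpotential at the point of $\Xc$ represented by $(t,S)$ is
\[
W_q=-\sum_{i=1}^r\bigl(q_i\,\alpha_i(t)\,e_i^*(S_3)+\alpha_i(t)\inv e_i^*(S_1)\bigr).
\]
In case {\rm(Gr)}, the summand $\widehat p_i/p_i$ of $W_q$ is the Stokes multiplier of $v_{i+k}$ in the expansion of $v_{i+k+1}$ in the preceding $k$ solutions. In this case all $\binom nk$ critical points of $W_q$, for $q\ne0$, lie on one fibre of $\check\pi$.
\end{thm}

\section{The variety $\Xo$ in terms of Stokes data}\label{s:Stokes}

If $k=1$ in case (Gr), then $\Xo=\bT$. We then take $M$ to be a point and the reader may go to Section~\ref{s:completion}. Otherwise let $G=SL_k$ in case (Gr), and let $G$ be as before in case (Fl).

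Let $T\subset G$ be the maximal torus, $\cW$ the Weyl group and $\Delta$ the set of roots. Let $\Lambda_0\subset\Lambda\subset\ft_\R$ be the coroot and coweight lattices. Choose a regular element $\xi\in\ft$ and a rational number $\nu$ as follows:
\[
\begin{array}{lll}
\text{(Gr)}&\nu=(n-k)/k,&\xi\in\C^*\cdot\operatorname{diag}(1,\zeta,\dots,\zeta^{k-1}),\quad\zeta=e^{2\pi i/k},\\
\text{(Fl)}&\nu=1/2,&\xi\in\C^*\cdot\ft_\R.
\end{array}
\]
There is a unique $\sigma\in\cW$ with $\sigma\xi=e^{2\pi i\nu}\xi$. It is a $k$-cycle in case (Gr) and $-1$ in case (Fl). So in both cases
\begin{equation}\label{e:elliptic}
\ft^\sigma=0.
\end{equation}
In particular $T^\sigma$ is finite, and all lifts of $\sigma$ to $G$ are conjugate under $T$. Fix a lift $\dot\sigma$ in the compact form $G_c$, equal to $\dot w_0$ in case (Fl). Put
\[
\lambda_0=\xi x^\nu dx,\qquad Q=\tfrac2{\nu+1}\,\xi x^{\nu+1}.
\]

For $\theta\in\R$, let $U_\theta$ be the unipotent group generated by the root subgroups for which $\alpha(Q)$ is real and positive along $\arg x=\theta$. Let $\theta_1<\dots<\theta_s$ be the directions in one full turn for which $U_\theta\ne1$.

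\begin{defn}
The variety of Stokes data is
\[
M=\{(S_1,\dots,S_s)\in U_{\theta_1}\times\dots\times U_{\theta_s}\mid S_s\cdots S_1=\dot\sigma\}.
\]
The group $T^\sigma$ acts on it by conjugation. We put $\Gamma=T^\sigma$ in case (Fl) and $\Gamma=1$ in case (Gr).
\end{defn}

\begin{prop}\label{p:product}
The variety $M$ is smooth, and there is a $\bT$-equivariant isomorphism $\Xo\cong(\bT\times M)/\Gamma$. Any $\bT$-invariant algebraic volume form on $\Xo$ is a constant multiple of $\Omega$.
\end{prop}

\begin{proof}
In case (Fl) we have $s=3$, and with a suitable starting direction the three groups are $U_+,U_-,U_+$. Thus $S\mapsto S_2$ identifies $M$ with $U_-\cap U_+\dot w_0U_+$. On the other hand $\Xo=U_-\cap B_+\dot w_0B_+$, with $T$ acting by conjugation. Define $\tau:\Xo\to T$ by $u\in U_+\dot w_0\tau(u)U_+$. Since $w_0=-1$, we have $\tau(tut\inv)=t^{-2}\tau(u)$. Hence $M=\tau\inv(1)$ is smooth, and $\Xo$ is the quotient of $T\times M$ by the $2$-torsion subgroup $T^\sigma$.

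In case (Gr) let $\tau=(p_1:\dots:p_n):\Xo\to(\C^*)^n/\C^*$. The cocharacter lattice of $\bT$ is $\Z[c]/(1+c+\dots+c^{n-1})$, and $\tau$ is equivariant for the endomorphism $1+c+\dots+c^{k-1}$, up to a power of $c$. This is a unit, with inverse $1+c^k+\dots+c^{k(k'-1)}$ where $kk'\equiv1$ modulo $n$. So $\Xo=\bT\times\tau\inv(1)$. The smooth variety $\tau\inv(1)=\Xo/\bT$ parametrises $n$-periodic sequences of lines $\ell_a\subset\C^k$ in which any $k$ consecutive lines are independent, up to $GL_k$.

We must identify this variety with $M$. Here $T^\sigma$ is the centre of $SL_k$, which acts trivially on $M$. So $M$ classifies Stokes filtrations of type $Q$ on the trivial local system $\C^k$, by the equivalence between Stokes factors and Stokes filtrations \cite{Bo3}. This equivalence is given by linear algebra and works in families. A Stokes filtration is a flag for each generic direction, ordered by growth. Where growth rates cross, the two adjacent flags must have a common splitting, which they order according to the respective growth rates.

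Put $y=n\theta/2\pi$. After shifting $\theta$, the growth rates are positive multiples of $-\cos(2\pi(y-a)/k)$, where $a$ runs through the $k$ integers nearest to $y$. They increase with $|y-a|$. So the $j$-th step of the flag is a subspace $E_{a,j}$ labelled by the $j$ nearest integers $a,\dots,a+j-1$. At $y=a+j/2$ it changes from $E_{a,j}$ to a different hyperplane $E_{a+1,j}$ of $E_{a,j+1}$. By induction $E_{a,j}=\ell_a+\dots+\ell_{a+j-1}$, where $\ell_a=E_{a,1}$ is the line of subdominant solutions. Thus any $k$ consecutive lines are independent. Conversely, this formula defines a Stokes filtration, since the lines split the flags on both sides of each crossing.

Finally, in both cases the divisor of an invertible function on $\Xo$ is a relation in $\operatorname{Pic}X$ among the boundary components. It follows that such a function is a constant times a character of $\tau$. If it is $\bT$-invariant it is therefore constant. Apply this to the ratio of two invariant volume forms.
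\end{proof}

We write $\dim M=2g$. Thus $2g=(k-1)(n-k-1)$ in case (Gr), and $2g=N-\operatorname{rank}G$ in case (Fl).

Let $P_i$ be homogeneous generators of $\C[\mathfrak g]^G=\C[\ft]^\cW$, of degrees $d_i$.

\begin{defn}\label{d:base}
The \emph{Hitchin base} $\fB$ is the space of maps $b=(b_i):\C\to\ft/\cW$ of the form
\[
b_i(x)=P_i(\xi)x^{\nu d_i}+\sum_{0\le j<\nu(d_i-1)-1}b_{ij}x^j.
\]
Equivalently, $b$ is a polynomial map which lifts near $\infty$ to a multivalued $\ft$-valued form $\lambda_b=\lambda_0+O(|x|^{-1-\epsilon})dx$. Let $\fB^\circ$ be the Zariski open subset on which the discriminant $\prod_{\alpha\in\Delta}\alpha(\lambda_b/dx)$ has $\ell=\nu|\Delta|$ simple zeros.
\end{defn}

Counting coefficients gives $\dim\fB=\sum_{j=1}^{k-1}\lfloor j\nu\rfloor$ in case (Gr) and $\sum_i(d_i/2-1)$ in case (Fl). Both sums equal $g$.

The set $\fB^\circ$ is nonempty. In case (Gr) it contains, after rescaling, the curve $y^k+ay+c=x^{n-k}$ for general $a$ and $c$, with $a=0$ if $k=2$. In case (Fl) the quadratic invariant is a nonzero multiple of $x$, and every other $b_i$ has a free constant term. So the evaluation map $\C\times\fB\to\ft/\cW$ is a submersion, and a general $b$ is transverse to the discriminant.

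\begin{example}
For $Gr_2(\C^5)$ we have $\nu=3/2$ and $s=5$. The surface $M$ parametrises five points on $\PP^1$ with neighbouring points distinct, and $\fB$ is the line of curves $y^2=x^3+b$.
\end{example}

\section{A hyperk\"ahler metric on the variety of Stokes data}\label{s:metric}

\subsection{The hyperk\"ahler quotient}
Fix an invariant form $\kappa$ on $\mathfrak g$ which is positive on $\ft_\R$. We consider pairs $(A,\varphi)$ on $\C$, where $A$ is a $G_c$-connection and $\varphi=\Phi\,dx$ takes values in $\mathfrak g$. We also write such a pair as the complex connection $D=A+\varphi+\varphi^*$. It is a \emph{solution} if it satisfies Hitchin's equations
\[
\bar\partial_A\varphi=0,\qquad F_A+[\varphi,\varphi^*]=0.
\]
In that case $D$ is flat.

On $|x|\ge1$ there is a model solution $D_0=(A_0,\lambda_0)$. Here $A_0$ is the flat connection on the bundle whose sections satisfy $v(e^{2\pi i}x)=\dot\sigma v(x)$. Extend the bundle and the pair smoothly over the unit disc. Since $G_c$ is simply connected, the extension of the bundle is unique, and gauge transformations extend over discs.

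A pair defines four skew-adjoint operators, namely the two covariant derivatives, $\ad(\Phi-\Phi^*)$ and $\ad i(\Phi+\Phi^*)$. We collect them into one operator $\hn_D$, and abbreviate $\hn_{D_0}$ to $\hn$. Let $\rho=(1+|x|^2)^{1/2}$ and let $\|\ \|$ be the norm of $L^2(\C)$. Define $E_2$, $E_1$ and $E_0$ as the completions of the compactly supported sections in the norms
\[
\|\rho\inv u\|+\|\hn u\|+\|\rho\hn^2u\|,\qquad \|a\|+\|\rho\hn a\|,\qquad \|\rho f\|.
\]
We apply Kato's inequality and the Sobolev inequalities for the cylindrical metric $\rho^{-2}|dx|^2$. They show that
\begin{equation}\label{e:Sob}
\rho|a|\in L^p_{\rm cyl}\quad\text{for $a\in E_1$ and $2\le p<\infty$},
\end{equation}
and that elements of $E_2$ are continuous and tend to $0$ at infinity. With the Leibniz rule, this makes multiplication continuous as a map $E_2\times E_j\to E_j$ and as a map $E_1\times E_1\to E_0$.

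Let $\cA=D_0+E_1$. Let $\cG$ and $\cG^\C$ be the groups of $G_c$-valued and $G$-valued gauge transformations $\gamma$ with $\gamma-1\in E_2$ in a faithful representation. They act smoothly on $\cA$.

\begin{lem}\label{l:linear}
{\rm(a)} For every $D\in\cA$, the operator $\hn_D^*\hn_D:E_2\to E_0$ on $\mathfrak g$-valued sections is an isomorphism.

{\rm(b)} Suppose a $G_c$-valued gauge transformation $\gamma$ carries one element of $\cA$ to another near $\infty$. Then $\gamma$ tends to some $t\in T^\sigma$, and $t\inv\gamma-1\in E_2$ near $\infty$.
\end{lem}

\begin{proof}
(a) On each circle $|x|=R\ge1$ we have
\begin{equation}\label{e:Hardy}
\textstyle\int|\hn u|^2\ge cR^{-2}\int|u|^2.
\end{equation}
For the root components of $u$ this holds because $\xi$ is regular. For the Cartan component it is Wirtinger's inequality, since the holonomy $\sigma$ has no eigenvalue $1$ by \eqref{e:elliptic}. Together with the Poincar\'e inequality on a disc, this gives $\|\rho\inv u\|\le C\|\hn u\|$. So for $f\in E_0$ the equation $\hn^*\hn u=f$ has a unique weak solution, and $\|\rho\inv u\|+\|\hn u\|\le C\|\rho f\|$.

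The four components of $\hn$ commute for $|x|\ge1$. Integration by parts, applied to cut-offs of $\rho u$, therefore also bounds $\|\rho\hn^2u\|$. This proves (a) for $D_0$.

For general $D$, approximating $D-D_0$ by compactly supported smooth sections shows that the operator changes by a compact one. So it has index $0$. An element of its kernel satisfies $\hn_Du=0$. It then has constant norm and hence vanishes.

(b) The hypothesis gives $\hn\gamma\in E_1$. By \eqref{e:Sob}, the cylindrical $L^4$ norm of $\rho\hn\gamma$ on $R<|x|<2R$ tends to $0$. So on these annuli $\gamma$ is uniformly close to a parallel section commuting with $\lambda_0$, that is, to an element $t$ of the finite group $T^\sigma$. Write $\gamma=te^u$ with $u$ small, and apply \eqref{e:Hardy}.
\end{proof}

As in \cite{Hi1}, the $L^2$ metric makes $\cA$ a flat hyperk\"ahler space. The pair $(\bar\partial_A,\varphi)$ is holomorphic for the complex structure $I$, and $D$ is holomorphic for $J$. Up to universal constants,
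\begin{equation}\label{e:forms}
\Omega_I=\omega_J+i\omega_K=\int\kappa(\delta A^{0,1}\wedge\delta\varphi),\qquad
\Omega_J=\omega_K+i\omega_I=\int\kappa(\delta D\wedge\delta D).
\end{equation}
Hitchin's equations are the moment map $\cA\to E_0\otimes\R^3$ for the action of $\cG$, which is free. At a solution, the derivatives of the three components of the moment map in the directions $I\hn_Du$, $J\hn_Du$, $K\hn_Du$ form a diagonal matrix with entries $\pm\hn_D^*\hn_Du$.

Lemma~\ref{l:linear}(a) and the implicit function theorem now give the usual conclusions. The set $\cM$ of solutions modulo $\cG$ has charts given by Coulomb slices. Its tangent spaces are quaternionic, and the three K\"ahler forms descend to closed forms. Thus $\cM$ is hyperk\"ahler \cite[Section~6]{Hi1} as soon as we know that it is finite-dimensional and Hausdorff. The implicit function theorem also gives:
\begin{itemize}
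\item[$(*)$] If $D'\in\cA$ is close to a solution, and either $D'$ is flat or $\bar\partial_{A'}\varphi'=0$, then $e^{iu}D'$ is a solution for a unique small $\mathfrak g_c$-valued $u\in E_2$. This $u$ depends smoothly on $D'$.
\end{itemize}
We will also use the following uniqueness statement:
\begin{itemize}
\item[$(**)$] If a $G$-valued gauge transformation $\gamma$ tends to $1$ at infinity and intertwines the flat connections, or the Higgs bundles, of two solutions in $\cA$, then $\gamma\in\cG$.
\end{itemize}
Indeed, $\operatorname{tr}\gamma^*\gamma$ is subharmonic and tends to its least possible value. So $\gamma$ is unitary, and Lemma~\ref{l:linear}(b) applies.

\subsection{The behaviour of solutions at infinity}
Let $(A,\varphi)\in\cA$ be a solution and put $a=\Phi-\xi x^\nu$. The entire function $P_i(\Phi)-P_i(\xi)x^{\nu d_i}$ is bounded for $|x|\ge1$ by $C\rho^{\nu(d_i-1)-1}\sum_{j=1}^{d_i}(\rho|a|)^j$. By \eqref{e:Sob} it is a polynomial of degree less than $\nu(d_i-1)-1$. So we have an $I$-holomorphic \emph{Hitchin map}
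\[
h:\cM\to\fB,\qquad (A,\varphi)\mapsto(P_i(\Phi)).
\]

We recall two local estimates for solutions, due to Simpson and Mochizuki; see \cite[Section~2]{Mo1}.
\begin{itemize}
\item[(E1)] If the eigenvalues of $\ad\Phi$ are bounded by $m$ on a disc of radius $2R$, then $|\Phi|\le C(m+R\inv)$ on the concentric disc of radius $R$.
\item[(E2)] Suppose that on a unit disc the eigenvalues are $O(d)$ and stay within $d/100$ of a fixed finite set whose minimal spacing is $d\ge1$. Then on a smaller disc the projections onto the corresponding sums of eigenspaces are within $O(e^{-\epsilon d})$ of the orthogonal projections.
\end{itemize}
We call a section \emph{negligible} if it and all its derivatives decay faster than any power of $|x|$.

\begin{lem}\label{l:decay}
Let $(A,\varphi)$ be any solution on $\C$ whose invariants $b=(P_i(\Phi))$ lie in $\fB$. Then outside a disc there is a unitary gauge in which $(A,\varphi)-(A_0,\lambda_b)$ is negligible. The disc and the estimates are uniform for $b$ in a bounded set.
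\end{lem}

\begin{proof}
Apply (E1) and (E2) on unit discs centred at large $x$, where $d$ is comparable to $|x|^\nu$. Let $\varpi$ be the projection onto the Cartan subalgebra $\ker\ad\Phi$ along the root spaces. Then $\varpi$ is exponentially close to its adjoint, which is the corresponding projection for $\Phi^*$. Hence $F_A=-[\varphi,\varphi^*]$ is exponentially small.

In local Coulomb gauges, elliptic estimates bound all derivatives of the solution polynomially in $|x|$. By interpolation $\varpi-\varpi^*$ is negligible. As $\varpi$ is holomorphic and $\varpi^*$ is antiholomorphic, the covariant derivative of $\varpi$ is negligible too.

The projections attached to Cartan subalgebras form a closed $G$-orbit, and the self-adjoint ones form the submanifold $G_c/N_{G_c}(T)$. Moving $\varpi$ to the nearest point of this submanifold reduces the structure group to $N_{G_c}(T)$. Up to negligible terms, $A$ preserves this reduction, has zero curvature, and $\varphi=\lambda_b$. Integrating the curvature radially from infinity, we find that $A$ differs negligibly from a flat $N_{G_c}(T)$-connection. Its holonomy lifts the monodromy $\sigma$ of $\lambda_b$, so it is conjugate to $\dot\sigma$ under $T\cap G_c$.
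\end{proof}

Thus every such solution is gauge equivalent to one in $\cA$. If it already lies in $\cA$, then by Lemma~\ref{l:linear}(b) the gauge of Lemma~\ref{l:decay} can be reached by an element of $\cG$. The group $T^\sigma$ of automorphisms of the model acts on $\cM$, preserving $h$ and the three K\"ahler forms.

\subsection{Comparison with Stokes data}
Let $\chi$ be a smooth function which steps from $0$ to $1$ in a small neighbourhood of $0$. For $S\in M$ put
\[
c_S(\theta)=e^{\chi(\theta-\theta_s)\log S_s}\cdots e^{\chi(\theta-\theta_1)\log S_1},\qquad Y_S=e^{-\re Q}\,c_S(\arg x).
\]
The equation $S_s\cdots S_1=\dot\sigma$ says that $Y_S$ is a single-valued frame on $|x|\ge1$. Extend it over the disc, and let $D_S$ be the connection for which it is flat. Then $D_S-D_0$ is negligible by the definition of $U_\theta$. Locally in $S$ we can choose the extension so that $D_S\in\cA$ depends holomorphically on $S$.

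We use two known theorems.
\begin{itemize}
\item[(RH)] A flat connection on $\C$ which differs negligibly from $D_0$ is carried to $D_S$, for a unique $S\in M$, by some $\gamma$ with $\gamma-1$ negligible. The element $S$ is unchanged by gauge transformations tending to $1$. Every $S\in M$ is the Stokes data of an algebraic $G$-connection on $\mathbb A^1$ of formal type $d+dQ$.
\end{itemize}
This is the irregular Riemann-Hilbert correspondence in the $C^\infty$ form of \cite[Section~4]{Bo1} and \cite{Bo2}; note that $D_0$ and $d+dQ$ differ by the unitary gauge transformation $e^{i\im Q}$. The ramified case \cite{BY} follows on a cyclic cover from the uniqueness of the sectorial solutions.
\begin{itemize}
\item[(KH)] Let a semisimple algebraic connection on $\mathbb A^1$ have formal monodromy of finite order. Then it has a harmonic metric which is comparable at $\infty$ with the model metric. The eigenvalues of its Higgs field are the halves of the differentials of the irregular values, up to $O(|x|^{-1-\epsilon})dx$.
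\end{itemize}
See \cite{Sa}, \cite[Theorem~0.1]{BB} and, for ramified singularities, \cite{Mo2}.

\begin{prop}\label{p:comparison}
The space $\cM$ is a hyperk\"ahler manifold, and there is a $T^\sigma$-equivariant biholomorphism $(\cM,J)\cong M$. Under it the form $\Omega_J$ is algebraic.
\end{prop}

\begin{proof}
Put a solution in the gauge of Lemma~\ref{l:decay}. The difference $\lambda_b-\lambda_0$ can be removed from $D$ by a gauge transformation in $\cG^\C$ which near $\infty$ is $\exp\bigl(2\re\int_\infty^x(\lambda_b-\lambda_0)\bigr)$. So (RH) defines a map $\cM\to M$, and the solution is $\cG^\C$-equivalent to $D_S$. This map is injective by $(**)$.

For surjectivity, take the algebraic connection with Stokes data $S$. Its differential Galois group contains $\dot\sigma$ and the exponential torus, whose centraliser is $T$. A parabolic subgroup containing both contains $T$, and it equals $G$ by \eqref{e:elliptic}. So the Galois group is reductive, and (KH) applies to a faithful representation of $G$.

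The tensors defining $G$ are flat and bounded. Their squared norms are subharmonic on $\C$, hence constant. By the Bochner formula they are then parallel for $A$ and are killed by $\varphi+\varphi^*$. So the solution reduces to a compact subgroup of $G$, which we may conjugate into $G_c$. The statement on eigenvalues in (KH), applied to the summands of tensor powers, shows that its invariants lie in $\fB$. By Lemma~\ref{l:decay} it defines a point of $\cM$, whose Stokes data is $S$ up to $T^\sigma$. Thus the map is bijective.

By $(*)$, applied to a fixed $\cG^\C$-translate of the family $D_S$, the inverse map $M\to\cM$ is smooth and $J$-holomorphic. Each chart of $\cM$ is therefore a countable union of compact sets, and so is finite-dimensional by Baire's theorem. A bijective holomorphic map of complex manifolds is biholomorphic. In particular $\cM$ is Hausdorff.

Finally, let $\eta=Y_S\inv\delta Y_S$, which equals $c_S\inv\delta c_S$ for $|x|\ge1$. Then $\delta D_S$ is conjugate to $-d\eta$. By \eqref{e:forms} and Stokes' theorem, $\Omega_J$ is a constant multiple of $\oint\kappa(\eta,d\eta')$. This is polynomial in the entries of the $S_j$ and their variations.
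\end{proof}

From now on we identify $\cM$ with $M$.

\section{The fibres of the Hitchin map}\label{s:Hitchin}

For $\theta\in\R$, let $R_\theta$ pull back a solution by $x\mapsto e^{i\theta}x$ and then multiply $\varphi$ by $e^{-i(\nu+1)\theta}$. This preserves the model, and so it defines a continuous action of $\R$ on $M$ by isometries. We have
\begin{equation}\label{e:rotation}
R_\theta^*\Omega_I=e^{-i(\nu+1)\theta}\Omega_I,\qquad R_\theta^*b_{ij}=e^{i(j-\nu d_i)\theta}b_{ij}.
\end{equation}
Since $R_\theta$ acts trivially on cohomology, $\Omega_I$ is exact.

\begin{prop}\label{p:proper}
The map $h$ is proper and surjective, and its fibres are complex Lagrangian subvarieties of $(M,I,\Omega_I)$. The metric on $M$ is complete.
\end{prop}

\begin{proof}
Take a sequence of solutions with bounded invariants. Outside a disc, a subsequence converges in $E_1$ by Lemma~\ref{l:decay}. On a larger disc the Higgs fields and the curvatures are bounded by (E1). So a further subsequence converges there up to gauge, by Uhlenbeck compactness. Patching the two gauges over an annulus gives convergence in $M$. Hence $h$ is proper.

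An exact holomorphic $2$-form on a compact K\"ahler manifold is zero. Applying this to resolutions of the components of a fibre, we see that the fibres are isotropic for $\Omega_I$. They therefore have dimension at most $g$. As $\dim\fB=g$, they have pure dimension $g$. So $h$ is open, and being proper it is surjective.

For completeness, consider the proper function
\[
R=\max\bigl(1,\ |b_{ij}|^{1/(\nu d_i-j)}\bigr)
\]
on $M$. The eigenvalues of $\Phi$ are $O(R^\nu)$ on $|x|\le2R$, so $|\Phi|\le CR^\nu$ on $|x|\le R$ by (E1). For a unit tangent vector, the polynomial $\delta b_i=dP_i(\Phi)\,\delta\Phi$ therefore has $L^2$ norm at most $CR^{\nu(d_i-1)}$ on $|x|\le R$. The monomials $x^j$ are orthogonal on this disc, so
\[
|\delta b_{ij}|\le CR^{\nu d_i-j}\,R^{-\nu-1}.
\]
Thus $\log R$ is a proper Lipschitz function, and $M$ is complete.
\end{proof}

Now let $b\in\fB^\circ$, and let $Z\subset\C$ be the set of zeros of its discriminant. The monodromy of $\lambda_b$ around each point of $Z$ is a reflection, and these reflections generate $\cW$. To see this, take the product of $\alpha(\lambda_b/dx)$ over the roots whose reflections are not in the monodromy group. It is a polynomial without zeros, while each factor grows like $x^\nu$. So the product is empty.

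Let $\Sigma\to\PP^1$ be the smooth projective $\cW$-cover on which $\lambda_b$ is single-valued. Let $\cL$ and $\fj$ be the sheaves on $\PP^1$ of $\cW$-equivariant locally constant maps $\Sigma\to\Lambda$ and holomorphic maps $\Sigma\to\ft$, respectively. By \eqref{e:elliptic} their sections vanish at $\infty$. Put
\[
H=H^1(\PP^1,\cL),\qquad V=H\otimes\R.
\]
By Hodge theory on $\Sigma$, the map $\eta\mapsto\eta^{0,1}$ identifies $V$ with $H^1(\PP^1,\fj)$. The map $\delta b\mapsto\delta\lambda_b$ identifies $T_b\fB$ with the space of equivariant holomorphic $\ft$-valued $1$-forms on $\Sigma$, which is its Serre dual.

\begin{prop}\label{p:fibre}
For $b\in\fB^\circ$, the map $h$ is a submersion along $F=h\inv(b)$, and $V$ acts transitively on $F$ with stabiliser $H$. There are universal nonzero constants $e$ and $e'$ such that
\[
\Omega_I(v,\eta)=e\int_\C\kappa(\delta\lambda\wedge\eta),\qquad
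[\omega_I|_F](\eta,\eta')=e'\int_\C\kappa(\eta\wedge\eta')
\]
for $\eta,\eta'\in V$ and any tangent vector $v$ to $M$ along $F$ with $dh(v)=\delta\lambda$. All fibres of $h$ are connected.
\end{prop}

\begin{proof}
A Higgs field with invariants $b$ is regular at every point, because the discriminant has simple zeros. So any two are locally conjugate. The centraliser of such a field in the adjoint group has connected fibres and Lie algebra $\fj$; see \cite[Section~2]{Ng}. Its sheaf of sections is thus $\cJ=\fj/\cL$, by means of $\exp(2\pi i\,\cdot)$.

Near $\infty$, each Higgs bundle in $F$ is isomorphic to $(\bar\partial_{A_0},\lambda_b)$ by a gauge transformation tending to $1$. Indeed, by Lemma~\ref{l:decay} we can conjugate $\varphi$ to $\lambda_b$ exactly, and what remains is an abelian $\bar\partial$-equation with negligible right-hand side. Comparison with one chosen point of $F$ therefore gives a map
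\[
F\to H^1(\PP^1,\cJ),
\]
and this map is injective by $(**)$. We have an exact sequence
\[
0\to V/H\to H^1(\PP^1,\cJ)\to H^2(\PP^1,\cL)=\Lambda/\Lambda_0,
\]
where the last equality holds because the monodromy group is $\cW$. The exponential map of $G$ identifies $\Lambda/\Lambda_0$ with the centre of $G$. It identifies the last arrow with the obstruction to lifting the structure group to $G$, relative to the given lift near $\infty$. So $F$ maps into $V/H$.

Represent $\eta\in V$ by a closed form with compact support in $\C\setminus Z$. The variation $\delta A^{0,1}=2\pi i\,\eta^{0,1}$, $\delta\varphi=0$ defines, by $(*)$, a vector field near $F$ which is tangent to the fibres of $h$. Its flow on $F$ is complete because $F$ is compact, and it acts on $V/H$ by translation along $\eta$. Hence $F=V/H$. The formula for $\Omega_I$ follows from \eqref{e:forms}. Since $\Omega_I$ is nondegenerate and the action is locally free, no $\eta\ne0$ annihilates the image of $dh$. So $dh$ is surjective.

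It suffices to compute $[\omega_I|_F]$ when $\eta$ and $\eta'$ are Poincar\'e dual to closed curves in $\C\setminus Z$ with coefficients in $\Lambda_0$, as such classes span $V$. Then $2\pi i\eta=\gamma\inv d\gamma$ for a section $\gamma$ of the centraliser which equals $1$ away from the curve, and likewise for $\eta'$. Change a point of $F$ by a compactly supported complex gauge transformation so that $\Phi$ is normal near both curves. The pairs
\[
\bigl(A+2\pi i(t\eta+t'\eta'),\ \varphi\bigr),\qquad (t,t')\in\R^2,
\]
are then periodic up to the commuting elements $\gamma,\gamma'$ of $\cG$. They form a $2$-torus in $\cA/\cG$. Each pair is carried to the corresponding point of $F$ by a unique $e^{iu}$, and rescaling $u$ deforms this torus to the one spanned by $\eta$ and $\eta'$ in $F$.

The form $\omega_I$ and its moment map define a cohomology class on $\cA/\cG$ which restricts to $[\omega_I]$ on $M$. On the first torus we evaluate this class using the flat $\cG$-connection given by the displayed lift, so that the moment map does not contribute. The value is a universal multiple of $\int\kappa(\eta\wedge\eta')$.

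Lastly, $h$ is proper and open and its general fibre is connected. By Stein factorisation all of its fibres are connected.
\end{proof}

\section{The lattice of a fibre and its Langlands dual}\label{s:lattice}

Fix $b\in\fB^\circ$ and a base point near $\infty$. Choose standard loops $\gamma_1,\dots,\gamma_\ell$ around the points of $Z$, whose product is a large circle. Their monodromies are reflections $s_i$ in roots $a_i$, with $s_1\cdots s_\ell=\sigma$. Put $\beta_i=s_1\cdots s_{i-1}a_i$.

A vector $y\in\R^\ell$ defines a cocycle on $\pi_1(\C\setminus Z)$ by $\gamma_i\mapsto y_ia_i^\vee$. Its value on the large circle, and the coboundary of $v\in\ft_\R$, are given by
\[
p(y)=\sum_iy_i\beta_i^\vee,\qquad \partial v=(a_1(v),\dots,a_\ell(v)),\qquad p\,\partial=1-\sigma.
\]
The group $H$ consists of the classes of $\Lambda$-valued cocycles which are trivial around each point of $Z\cup\{\infty\}$. Since $(1-s_i)\Lambda=\Z a_i^\vee$ and $1-\sigma$ is invertible on $\ft_\R$, we obtain
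\begin{equation}\label{e:split}
V=\ker p,\qquad H=V\cap\Z^\ell,\qquad \R^\ell=V\oplus\partial\ft_\R.
\end{equation}
Also $p(\Z^\ell)=\Lambda_0$, because the reflections in the $\beta_i$ generate $\cW$.

\begin{lem}\label{l:lattice}
In case {\rm(Gr)} we have $\Z^\ell=H\oplus\partial\Lambda$. In case {\rm(Fl)}, let $L=((T\cap G_c)\times F)/T^\sigma$. Then $L$ is a torus, and the map $(v,\eta)\mapsto\partial v+\eta$ identifies $H_1(L,\Z)\subset\ft_\R\oplus V$ with $\Z^\ell$.
\end{lem}

\begin{proof}
The first statement holds because $(1-\sigma)\Lambda=\Lambda_0$ for a $k$-cycle.

For the second, let $t=\exp(2\pi iv)$ lie in $T^\sigma$, so that $(1-\sigma)v\in\Lambda_0$. Choose $y\in\Z^\ell$ with $p(y)=(1-\sigma)v$, and put $\eta=y-\partial v\in V$. Consider the $\cJ$-torsor defined by $\eta$. It is trivialised near $\infty$ by the section $0$, since $p(\eta)=0$. It is trivialised on $\C$ by the section with value $\pm v$ at the base point, since $y$ is integral. The two trivialisations differ by $t=t\inv$. So translation by $\eta$ leaves a Higgs bundle on $\C$ unchanged, and alters its identification with the model by $t$. In other words, $t$ acts on $F$ as $\eta$ does.

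It follows that $\ft_\R\oplus V$ acts transitively on $L$, and that $(v,\eta)$ acts trivially exactly when $\partial v+\eta\in\Z^\ell$.
\end{proof}

Now make the same constructions for the Langlands dual group, taking $\check\kappa=\kappa\inv$ and $\check\xi=z\kappa(\xi)$ for a constant $z\in\C^*$ to be chosen later. The rule $\check\lambda=z\kappa(\lambda)$ identifies $\check\fB$ with $\fB$. Corresponding points have the same set $Z$ and the same reflections $s_i$, with roots and coroots interchanged. Define
\[
(y,\check y)=\sum_iy_i\check y_i+\sum_{j<i}\beta_i(\beta_j^\vee)\,y_j\check y_i .
\]
The matrix of this pairing is unitriangular, so the pairing is perfect on $\Z^\ell\times\Z^\ell$.

\begin{lem}\label{l:pairing}
This pairing is block diagonal for the decompositions \eqref{e:split}. On $V\times\check V$ it is $\pm\int_\C\langle\eta\wedge\check\eta\rangle$. On the other block it is given by $(\partial v,\check\partial\check v)=\langle v,(1-\sigma)\check v\rangle$.
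\end{lem}

\begin{proof}
We have $s_1\cdots s_{i-1}v=v-\sum_{j<i}a_j(v)\beta_j^\vee$. Applying $\beta_i$ gives
\[
a_i(v)+\sum_{j<i}a_j(v)\,\beta_i(\beta_j^\vee)=\beta_i(v).
\]
Hence $(\partial v,\check y)=\langle v,\check p(\check y)\rangle$. The sum of our pairing and the one with the two groups interchanged is $\langle p(y),\check p(\check y)\rangle$. Therefore
\[
(y,\check\partial\check v)=\langle p(y),(1-\sigma)\check v\rangle-\langle p(y),\check v\rangle=-\langle p(y),\sigma\check v\rangle.
\]
These two formulas prove the first and last assertions.

For the second, draw disjoint rays from the points of $Z$ to infinity, such that $\gamma_i$ crosses only the $i$-th ray. The class $y\in V$ is Poincar\'e dual to the sum of these rays with coefficients $y_ia_i^\vee$. Far out the rays may be merged. In a common trivialisation their coefficients are $y_i\beta_i^\vee$, and these cancel. Draw the rays for $\check y$ so that they merge at a slightly displaced point. The $j$-th ray for $y$ then crosses the $i$-th ray for $\check y$ once if $j<i$, and not at all if $j>i$. The two $i$-th rays meet at their branch point. On the local double cover this is one transverse crossing, so it contributes $\frac12\beta_i(\beta_i^\vee)y_i\check y_i=y_i\check y_i$. The total is $(y,\check y)$, up to an overall orientation sign.
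\end{proof}

\section{Completion of the proof of Theorem~\ref{t:main}}\label{s:completion}

\begin{proof}[Proof of {\rm(a)} and {\rm(b)}]
Write points of $\bT$ as $\exp2\pi(\mu+i\vartheta)$. For an inner product $\mathsf g_\bT$ on the real span of the cocharacters, give $\bT$ the flat metric $\mathsf g_\bT(d\mu,d\mu)+\mathsf g_\bT(d\vartheta,d\vartheta)$. Give $M$ its hyperk\"ahler metric, scaled so that $|e'|=1$, and the complex structure $J$. The product metric is complete by Proposition~\ref{p:proper}, and it is Ricci-flat. The group $\Gamma$ acts freely by holomorphic isometries, so the metric descends to $\Xo$ by Proposition~\ref{p:product}.

The product of $\Omega_J^g$ with the invariant volume form of $\bT$ is parallel and $\bT$-invariant. It is algebraic by Proposition~\ref{p:comparison}. By Proposition~\ref{p:product} it is a constant multiple of $\Omega$. This proves (a).

Define $\pi=(\mu,h)$. This descends to $\Xo$, and its target is a real affine space of dimension $\dim\bT+2g=N$. By Propositions~\ref{p:proper} and~\ref{p:fibre} and Lemma~\ref{l:lattice}, it is proper and surjective with connected fibres, and it is a torus bundle where $b\in\fB^\circ$. On the smooth locus of a fibre of $h$ we have $\omega_J=\omega_K=0$, and hence $\Omega_J^g=i^g\omega_I^g$. So every fibre of $\pi$ is Lagrangian, and $\Omega$ has one and the same phase on all of them. This proves (b).
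\end{proof}

\begin{proof}[Proof of {\rm(c)}]
We first pair the lattices. In case (Fl), Lemmas~\ref{l:lattice} and~\ref{l:pairing} give a perfect pairing of $H_1(L,\Z)$ with $H_1(\check L,\Z)$. It is the sum of $2\langle v,\check v\rangle$ and $\pm\int\langle\eta\wedge\check\eta\rangle$. Thus it does not depend on the choice of loops, and it is a pairing of local systems. We take $\mathsf g_\bT=2\kappa$ and $\check{\mathsf g}_\bT=2\check\kappa$. These are mutually inverse under the pairing.

In case (Gr) the fibres are products, and the same two lemmas show that $H$ and $\check H$ are dual. By the proof of Proposition~\ref{p:product}, the map $\tau$ identifies the cocharacter lattice of $\bT$ with $\Z^n/\Z(1,\dots,1)$. The weights of the $n$ summands of \eqref{e:WGr} generate the character lattice of $\check\bT$, subject only to having sum zero. Matching these two sets of generators makes $\bT$ and $\check\bT$ dual tori. We take any $\mathsf g_\bT$, and let $\check{\mathsf g}_\bT$ be its inverse.

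It remains to compare the affine structures, which we can do on each factor separately. On the torus factor $\mathsf a=\mathsf g_\bT\delta\mu$ and $\mathsf c=\delta\mu$. So the identification $\check\mu=\mathsf g_\bT\mu$ interchanges the two structures.

On the factor $M$, the class $\mathsf a(v)$ is $[\iota_v\omega_J]$. The expansion of $\Omega_J^g$ to first order in $\omega_K$ shows that $\mathsf c(v)$ is the vector $\eta$ with $\iota_\eta[\omega_I]=\pm[\iota_v\omega_K]$. Since $\iota_v\Omega_I$ is a holomorphic $1$-form on $F$, it follows that $\mathsf g=[\omega_I](\cdot,I\cdot)$. By Proposition~\ref{p:fibre} this is the Hodge inner product $\int\kappa(\eta\wedge*\eta')$ on harmonic forms. As $\check\kappa=\kappa\inv$, we have $\check{\mathsf g}=\mathsf g\inv$.

The first formula of Proposition~\ref{p:fibre} now shows that, as elements of $\check V$,
\[
\mathsf a(\delta\lambda)=[\re(e_1\kappa(\delta\lambda))],\qquad
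\check{\mathsf c}(\delta\check\lambda)=[\re(e_2\,\delta\check\lambda)].
\]
Here $e_1,e_2\in\C^*$ are constants which do not depend on $z$. Choose $z=e_1/e_2$. Then $\mathsf a=\check{\mathsf c}$, and consequently $\check{\mathsf a}=\check{\mathsf g}\check{\mathsf c}=\mathsf g\inv\mathsf a=\mathsf c$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:compact}]
The K\"ahler form of $\Xo$ is exact, because $\Omega_I$ and the K\"ahler form of $\bT$ are. As $\Xo$ is affine, it equals $dd^cf$ for a function $f$. Let $\psi=-\log\|\Omega\inv\|^2$ for a positively curved metric on $K_X\inv$. This is an exhaustion of $\Xo$, and $dd^c\psi$ extends to a K\"ahler form on $X$.

Choose $c$ such that $\psi<c-1$ on the given fibres. For large $m$, the function $m(\psi-c)$ is less than $f-1$ on those fibres and greater than $f+1$ near $\psi=c+1$. Take its regularised maximum with $f$ on $\{\psi\le c+1\}$, continue by $m(\psi-c)$, and apply $dd^c$.
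\end{proof}

\section{The superpotential written in terms of Stokes data}

\begin{proof}[Proof of Theorem~\ref{t:W}]
In case (Fl), the pair $(t,S)$ represents the flag $tS_2B_+$. Since $t\dot w_0t=\dot w_0$, we have
\[
tS_2t=(tS_3\inv t\inv)\,\dot w_0\,(t\inv S_1\inv t)\in B_-.
\]
Substituting this into \eqref{e:WFl} gives the stated formula.

In case (Gr), the columns $v_a$ span the subdominant lines $\ell_a$, and the description of $\widehat p_i/p_i$ is Cramer's rule. By homogeneity, the critical points of $W_q$ are translates of those of $W_1$ by one element of $\check\bT$. By \cite{Ka}, the critical points of $W_1$ are the $\binom nk$ fixed points of the cyclic shift $v_a\mapsto v_{a+1}$ on the Grassmannian. At such a point all the $|p_i|$ are equal, so $\mu=0$.

It remains to compute $h$. The image of a critical point in $M$ is fixed by the shift. The shift has finitely many fixed points on $M$, since $M=\tau\inv(1)$ is a shift-invariant subvariety of the Grassmannian. For $\theta=2\pi k/n$ the map $R_\theta$ is simply the pull-back of connections by a rotation, and it moves the index of the subdominant lines by $k$. As $k$ is prime to $n$, this map has the same fixed points as the shift. The connected group of all the $R_\theta$ preserves this finite set, and therefore fixes it pointwise. By \eqref{e:rotation}, all the $b_{ij}$ vanish there. Hence $\check\pi$ takes the same value at every critical point.
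\end{proof}

\begin{thebibliography}{99}

\bibitem{Au} D.~Auroux, \emph{Mirror symmetry and T-duality in the complement of an anticanonical divisor}, J. G\"okova Geom. Topol. \textbf{1} (2007).

\bibitem{BBMY} R.~Bezrukavnikov, P.~Boixeda Alvarez, M.~McBreen and Z.~Yun, \emph{Non-abelian Hodge moduli spaces and homogeneous affine Springer fibers}, preprint (2022).

\bibitem{BB} O.~Biquard and P.~Boalch, \emph{Wild non-abelian Hodge theory on curves}, Compos. Math. \textbf{140} (2004).

\bibitem{Bo1} P.~Boalch, \emph{Symplectic manifolds and isomonodromic deformations}, Adv. Math. \textbf{163} (2001).

\bibitem{Bo2} P.~Boalch, \emph{Quasi-Hamiltonian geometry of meromorphic connections}, Duke Math. J. \textbf{139} (2007).

\bibitem{Bo3} P.~Boalch, \emph{Topology of the Stokes phenomenon}, Proc. Sympos. Pure Math. \textbf{103} (2021).

\bibitem{BY} P.~Boalch and D.~Yamakawa, \emph{Twisted wild character varieties}, arXiv:1512.08091.

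\bibitem{Ch} C.~H. Chow, \emph{The $D_\hbar$-module mirror conjecture for flag varieties}, arXiv:2311.15523.

\bibitem{CJL} T.~Collins, A.~Jacob and Y.-S. Lin, \emph{Special Lagrangian submanifolds of log Calabi-Yau manifolds}, Duke Math. J. \textbf{170} (2021).

\bibitem{DP} R.~Donagi and T.~Pantev, \emph{Langlands duality for Hitchin systems}, Invent. Math. \textbf{189} (2012).

\bibitem{FN} L.~Fredrickson and A.~Neitzke, \emph{From $S^1$-fixed points to $\mathcal W$-algebra representations}, arXiv:1709.06142.

\bibitem{GMN} D.~Gaiotto, G.~Moore and A.~Neitzke, \emph{Wall-crossing, Hitchin systems, and the WKB approximation}, Adv. Math. \textbf{234} (2013).

\bibitem{HT} T.~Hausel and M.~Thaddeus, \emph{Mirror symmetry, Langlands duality, and the Hitchin system}, Invent. Math. \textbf{153} (2003).

\bibitem{Hi1} N.~Hitchin, \emph{The self-duality equations on a Riemann surface}, Proc. London Math. Soc. \textbf{55} (1987).

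\bibitem{Hi2} N.~Hitchin, \emph{The moduli space of special Lagrangian submanifolds}, Ann. Scuola Norm. Sup. Pisa \textbf{25} (1997).

\bibitem{HKL} H.~Hong, Y.~Kim and S.-C. Lau, \emph{Immersed two-spheres and SYZ with application to Grassmannians}, J. Differential Geom. \textbf{125} (2023).

\bibitem{Ka} S.~Karp, \emph{Moment curves and cyclic symmetry for positive Grassmannians}, Bull. London Math. Soc. \textbf{51} (2019).

\bibitem{LT} T.~Lam and N.~Templier, \emph{The mirror conjecture for minuscule flag varieties}, Duke Math. J. \textbf{173} (2024).

\bibitem{MR} R.~J. Marsh and K.~Rietsch, \emph{The $B$-model connection and mirror symmetry for Grassmannians}, Adv. Math. \textbf{366} (2020), 107027.

\bibitem{Mc} R.~McLean, \emph{Deformations of calibrated submanifolds}, Comm. Anal. Geom. \textbf{6} (1998).

\bibitem{Mo1} T.~Mochizuki, \emph{Asymptotic behaviour of certain families of harmonic bundles on Riemann surfaces}, J. Topol. \textbf{9} (2016).

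\bibitem{Mo2} T.~Mochizuki, \emph{Good wild harmonic bundles and good filtered Higgs bundles}, SIGMA \textbf{17} (2021).

\bibitem{Ng} B.~C. Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES \textbf{111} (2010).

\bibitem{NNU} T.~Nishinou, Y.~Nohara and K.~Ueda, \emph{Toric degenerations of Gelfand-Cetlin systems and potential functions}, Adv. Math. \textbf{224} (2010).

\bibitem{Ri} K.~Rietsch, \emph{A mirror symmetric construction of $qH^*_T(G/P)_{(q)}$}, Adv. Math. \textbf{217} (2008).

\bibitem{Sa} C.~Sabbah, \emph{Harmonic metrics and connections with irregular singularities}, Ann. Inst. Fourier \textbf{49} (1999).

\bibitem{STWZ} V.~Shende, D.~Treumann, H.~Williams and E.~Zaslow, \emph{Cluster varieties from Legendrian knots}, Duke Math. J. \textbf{168} (2019).

\bibitem{SYZ} A.~Strominger, S.-T. Yau and E.~Zaslow, \emph{Mirror symmetry is T-duality}, Nuclear Phys. B \textbf{479} (1996).

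\bibitem{YY} Z.~Yu and H.~Yuan, \emph{Family Floer SYZ mirror algorithm for the Grassmannian $Gr(2,4)$}, arXiv:2607.03843.

\end{thebibliography}
\end{document}
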